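\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\I{\mathrm{I}}
\def\OS{\mathrm{S}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\D{\mathbb{D}}
\def\T{\mathbb{T}}
\def\FF{\mathcal{F}}
\def\WA{\mathcal{A}}
\def\CC{\mathcal{C}}
\def\e{\mathbf{e}}
\def\dz{\partial_{\overline{z}}}
\def\dk{\partial_{\overline{k}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[A characterisation of Dirichlet-to-Neumann maps]{On the characterisation of Dirichlet-to-Neumann maps in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem of deciding which operators on the circle are Dirichlet-to-Neumann maps of conductivities in the disc. For resistor networks this was solved by Curtis, Ingerman and Morrow and by Colin de Verdi\`ere, Gitler and Vertigan in terms of the signs of certain minors. Ingerman and Morrow showed that analogous sign conditions are necessary in the continuum. Here we give a necessary and sufficient condition for conductivities $\sigma$ that equal one near the boundary and satisfy $\log\sigma\in H^1$. The $n\times n$ minors of the integrated kernel, divided by those of the unit conductivity, must be bounded below by $cn^{-A}$ for some $c,A>0$. The best exponent is $\frac{1}{8\pi}\int|\nabla\log\sigma|^2$. The proof rests on the nonlinear Plancherel identity for the $\overline{\partial}$-Dirac system.
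\end{abstract}

\maketitle

\section{Introduction}

A sequence $(c_j)$ consists of the Fourier coefficients of a positive measure on the circle exactly when the Toeplitz matrices $(c_{i-j})_{i,j=1}^n$ are positive semidefinite. The size of their determinants then measures regularity. If the measure has a density $e^{V}$, where $V$ has mean zero, the strong Szeg\H{o} theorem states that
$$
\lim_{n\to\infty}\log\det(c_{i-j})_{i,j=1}^n=\sum_{j\ge1}j|\widehat{V}(j)|^2;
$$
see \cite[Chapter 6]{Si2}. Thus the existence of the measure, and a Sobolev norm of the logarithm of its density, can both be read from finite matrices of data.

We will prove a result of this type for Calder\'on's problem in the unit disc $\D$. The Dirichlet-to-Neumann map $\Lambda_\sigma$ sends the values on $\T=\partial\D$ of a solution to $\nabla\cdot(\sigma\nabla u)=0$ to its normal current. We work with the class $\CC$ of positive conductivities for which $\log\sigma$ belongs to $H^1(\D)$ and has compact support in $\D$, and we write
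$$
E(\sigma)=\frac{1}{8\pi}\int_\D|\nabla\log\sigma|^2.
$$
That $\Lambda_\sigma$ determines $\sigma$ was proved by Nachman \cite{N} for conductivities with two derivatives, by Brown and Uhlmann \cite{BU} with one derivative, and by Astala and P\"aiv\"arinta \cite{AP} for those bounded above and below. Nachman, Regev and Tataru \cite{NRT} proved it for a class containing $\CC$. See \cite{CW,F} for recent results on Schr\"odinger potentials.

The companion problem of characterising the operators $\Lambda_\sigma$ is also an old one (see for example \cite{U}), and much less is known about it. For planar resistor networks there is a complete answer \cite{CIM,CGV}: a symmetric matrix with vanishing row sums is a response matrix if and only if its circular minors have the correct signs. Ingerman and Morrow \cite{IM} took up the continuous problem. They proved that if $K$ is the kernel of $\Lambda_\sigma$, then $\det(K(t_i,y_j))$ has a prescribed sign whenever the $t_i$ and the $y_j$ lie in order on complementary arcs. Characterisations are known for layered media \cite{I} and for the Laplace equation on surfaces \cite{HM,Sh}. To our knowledge there has been none for a class of nonradial conductivities. Sign conditions alone cannot suffice, as they also hold for a disc with a hole (see Remark~\ref{hole}).

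Here we show that a quantitative sign condition is necessary and sufficient. We identify $x\in\R/2\pi\mathbb{Z}$ with $e^{ix}\in\T$. We call an operator $\Lambda$ \emph{admissible} if $\Lambda1=0$ and $\Lambda-\Lambda_1$ is an integral operator whose kernel $B$ is real, symmetric and real analytic. Away from the diagonal, the kernel of $\Lambda$ is then
$$
K(x,y)=-\frac{1}{4\pi\sin^2\frac{x-y}{2}}+B(x,y).
$$
Given distinct points $x_0,\ldots,x_n,y_1,\ldots,y_n$, arranged in any way on the circle, we define a minor of order $n$ by
$$
M_\Lambda(x;y)=\det\Big(\int_{x_0}^{x_i}K(t,y_j)\,dt\Big)_{i,j=1}^n,
$$
where each integral is taken along the oriented arc that avoids $y_j$. The entries are the currents through arcs produced by point voltages. If the $x_i$ and the $y_j$ lie on complementary arcs, then $M_\Lambda$ is an integral of the determinants of Ingerman and Morrow. In general these minors are analogues of the Pl\"ucker coordinates of a network \cite{L}. By Cauchy's determinant formula,
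$$
|M_{\Lambda_1}(x;y)|=\frac{\prod_{i<l}|\sin\frac{x_i-x_l}{2}|\prod_{j<l}|\sin\frac{y_j-y_l}{2}|}{(2\pi)^n\prod_{i,j}|\sin\frac{x_i-y_j}{2}|}\neq0,
$$
so we can define
$$
\delta_n(\Lambda)=\inf\frac{M_\Lambda(x;y)}{M_{\Lambda_1}(x;y)}.
$$
The infimum is over all minors of order at most $n$, those of order zero being equal to one. We will prove that \emph{$\Lambda=\Lambda_\sigma$ for some $\sigma\in\CC$ if and only if $\Lambda$ is admissible and there are $c,A>0$ such that}
\begin{equation}\label{cond}
\delta_n(\Lambda)\ge c\,n^{-A},\qquad n\ge1.
\end{equation}
\emph{In that case}
$$
\int_\D|\nabla\log\sigma|^2=-8\pi\lim_{n\to\infty}\frac{\log\delta_n(\Lambda)}{\log n}.
$$
No smallness is assumed. The maps of smooth conductivities in $\CC$ are singled out in Remark~\ref{smooth}. We do not treat conductivities with jumps, or remove the normalisation $\sigma=1$ near the boundary.

Our main tool is the Plancherel identity of Beals and Coifman \cite{BC} for the scattering transform of the $\overline{\partial}$-Dirac system. In the account of Astala, Faraco and Rogers \cite{AFR}, which builds on work of Sung \cite{Su} and Perry \cite{P}, one differentiates the scattering solutions in the spectral parameter and finds, by uniqueness, the same system with the two variables exchanged. The identity is then carried to rough potentials by continuity, using the decay of the Cauchy transform of a modulated function. This second step was later achieved in all of $L^2$ in \cite{NRT}. Our starting point is that the first step only involves the solutions outside the support of the potential. It can therefore be performed for an operator that is not known to come from any conductivity. Condition \eqref{cond} will place the resulting scattering data in $L^2$, and Plancherel's identity will then supply the conductivity and its energy.

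In the second section we collect what we need about the scattering transform, and in the third we prove that \eqref{cond} is necessary. In the fourth we construct scattering data from an operator satisfying \eqref{cond}. In the last section we show that the associated potential is supported in the disc and complete the proof.

\section{The Plancherel identity in $L^2$}

We write $e_k(z)=e^{\overline{k}\overline{z}-kz}$, and $\dz^{-1}$ for convolution with $\frac{1}{\pi z}$. For a Schwartz function $q$, the system
\begin{equation}\label{zsys}
\dz\psi_1=q\overline{\psi_2},\qquad\dz\psi_2=q\overline{\psi_1}
\end{equation}
has a unique solution $\psi=e^{kz}m$ with $m(z,k)\to(1,0)$ as $|z|\to\infty$. The scattering transform is
$$
\FF[q](k)=\frac1\pi\int_{\R^2}e_k(z)\,q(z)\,\overline{m_1(z,k)}\,dz.
$$
This is the transform of \cite{AFR}, with $k$ written in place of $i\overline{k}/2$ and the factor $i/2$ omitted. It is a bijection of the Schwartz class, with inverse $b\mapsto\overline{\FF[\overline{b}]}$, and $\|\FF[q]\|_2=\|q\|_2$. The solutions are smooth and, with $b=\FF[q]$, they satisfy
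\begin{equation}\label{ksys}
\dk\psi_1=\overline{b}\,\psi_2,\qquad\partial_k\psi_2=b\,\psi_1,
\end{equation}
with $m(z,k)\to(1,0)$ as $|k|\to\infty$. For these facts see \cite{BC,Su} and \cite[Section 2]{AFR}.

We will use three results of Nachman, Regev and Tataru. First, $\FF$ extends to a norm-preserving homeomorphism of $L^2$ \cite[Theorem 1.2]{NRT}. Second, if $F\in L^4$ and $\dz F\in L^{4/3}$, then
\begin{equation}\label{nrt1}
\|F\|_4\le C\|\dz F-q\overline{F}\|_{4/3},
\end{equation}
where $C$ depends only on a bound for $\|q\|_2$. This is \cite[Theorem 1.1]{NRT} combined with Sobolev embedding. Third, by \cite[Corollary 2.2]{NRT} and the maximal theorem,
\begin{equation}\label{nrt2}
\big\|\dz^{-1}[e_kq]\big\|_{L^4(\C^2)}\le C\|q\|_2.
\end{equation}
This replaces the decay in $|k|$ that is obtained from fractional derivatives of $q$ in \cite[Lemma 3.1]{AFR}.

The following lemma identifies scattering data that come from conductivities. Residue arguments of this kind go back at least to \cite{GM}.

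\begin{lem}\label{inverse}
Let $b\in L^2$ be smooth and suppose that
\begin{equation}\label{sym}
k\,b(k)=-\overline{k}\,\overline{b(-k)}.
\end{equation}
Then $q=\FF^{-1}[b]$ equals $\dz\ell$ for a real $\ell\in H^1_{\mathrm{loc}}$. There is an $\widetilde m\in(1,0)+L^4(\C^2)$ such that $e^{kz}\widetilde m$ solves \eqref{zsys} for almost every $k$ and \eqref{ksys} for almost every $z$. For each $z$, the system \eqref{ksys} has at most one solution $e^{kz}m$ with $m\in(1,0)+L^4(\C)$.
\end{lem}

\begin{proof}
Multiplying $b$ by real radial cut-offs, we obtain $b_n\in C^\infty_c$ that satisfy \eqref{sym} and converge to $b$ in $L^2$. The Schwartz functions $q_n=\FF^{-1}[b_n]$ converge to $q$ in $L^2$. Let $e^{kz}m^n$ be their scattering solutions. Then $v_n=m_1^n\pm m_2^n-1$ belongs to $L^4$ for each $k$ and solves $\dz v_n=\pm e_kq_n(1+\overline{v_n})$. Applying \eqref{nrt1}, with potential $\pm e_kq_n$, to $v_n-v_l\mp\dz^{-1}[e_k(q_n-q_l)]$, we find that
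$$
\|v_n-v_l\|_4\le C\big\|\dz^{-1}[e_k(q_n-q_l)]\big\|_4+C\|q_n-q_l\|_2\|v_l\|_4.
$$
The same holds with $q_l$ and $v_l$ replaced by zero. By \eqref{nrt2}, the sequence $v_n$ is therefore bounded, and then Cauchy, in $L^4(\C^2)$. This defines $\widetilde m$. A subsequence converges in $L^4$ on almost every slice in either variable, so both systems pass to the limit. If $e^{kz}m$ solves \eqref{ksys}, then $F=m_1\pm e_k\overline{m_2}$ solves $\dk F=\pm\overline{b}e_k\overline{F}$, and uniqueness follows from \eqref{nrt1}.

As gradients form a closed subspace of $L^2$, it remains to show that $q_n=\dz\ell_n$ with $\ell_n$ real. We drop the index, fix $z,c\in\C$, and set $\Theta(k)=c\psi_1+\overline{c}\overline{\psi_2}$. Then $\dk\Theta=\overline{b}\,\overline{\Theta}$, and by \eqref{sym},
$$
\frac1k\,\dk\big[\Theta(k)\Theta(-k)\big]=2\Re\Big(\frac{\overline{b(k)}}{k}\,\overline{\Theta(k)}\,\Theta(-k)\Big)
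$$
is real. Since $\Theta(k)\Theta(-k)\to c^2$ at infinity, the Cauchy--Pompeiu formula gives $\Im\big(\Theta(0)^2\big)=\Im(c^2)$. As $c$ is arbitrary, at $k=0$ we have
$$
\psi_1^2-\psi_2^2=1,\qquad\psi_1\overline{\psi_2}\in\R.
$$
Hence $\psi_1(z,0)$ and $\psi_2(z,0)$ are both real or both imaginary, and their sum never vanishes. The sum is continuous in $z$ and tends to one, so it equals $e^{\ell}$ with $\ell$ real. Adding the equations in \eqref{zsys} yields $q=\dz\ell$.
\end{proof}

\section{Lower bounds for the minors}

In this section we fix $\sigma=e^{2\ell}\in\CC$, with $\ell$ supported in a disc $\D_r=\{|z|<r\}$, $r<1$, and constants may depend on $\sigma$. We set $q=\dz\ell$, so that
\begin{equation}\label{energy}
E(\sigma)=\frac2\pi\|q\|_2^2.
\end{equation}

By Trudinger's inequality, $\sigma^{\pm1}\in L^p(\D)$ for all $p<\infty$. Given a smooth real $\varphi$ on $\T$, there is therefore a unique minimiser $u$ of $\int\sigma|\nabla u|^2$ among the functions in $W^{1,1}(\D)$ with trace $\varphi$. It is harmonic near $\T$, and $\Lambda_\sigma\varphi$ is its normal derivative. The operator $\Lambda_\sigma$ is symmetric and nonnegative, and it annihilates constants. Both $\nabla u$ and $\sigma\nabla u$ belong to $L^p$ for all $p<2$. Thus there is a real conjugate function $v$ with $\dz v=i\sigma\dz u$, whose tangential derivative on $\T$ is $\Lambda_\sigma\varphi$. The function $F=e^\ell u+ie^{-\ell}v$ belongs to $L^4(\D)$ and solves
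\begin{equation}\label{vekua}
\dz F=q\overline{F}.
\end{equation}

Fix $z_0=e^{ix_0}$. For $g\in L^{4/3}(\D_r)$, let $Gg$ be the solution to $\dz F=g$ in $\D$ that is imaginary on $\T$ and vanishes at $z_0$. Explicitly,
$$
Gg(z)=\int_{\D_r}\big(\alpha(z,w)g(w)+\beta(z,w)\overline{g(w)}\big)\,dw,
$$
where
$$
\alpha=\frac1\pi\Big(\frac{1}{z-w}-\frac{1}{z_0-w}\Big),\qquad\beta=\frac1\pi\Big(\frac{z_0}{1-z_0\overline{w}}-\frac{z}{1-z\overline{w}}\Big).
$$
Note that $Gg\in L^4(\D)$ and that $Gg$ is holomorphic for $r<|z|<1/r$. With $\nu=|q|^{1/2}$ and $\|\varepsilon\|_\infty\le1$, we define
$$
\OS_\varepsilon g=\nu\,G[\nu\varepsilon\overline{g}],\qquad g\in L^2(\D_r).
$$
Here and below, operators are linear over $\R$, and traces and determinants are taken over $\R$. For $\OS$ in the Schatten class $\mathfrak{S}_3$, the regularised determinant $\det_3(\I-\OS)=\det\big((\I-\OS)e^{\OS+\OS^2/2}\big)$ is Lipschitz on bounded sets and depends only on the nonzero eigenvalues. It vanishes exactly when $\I-\OS$ is not invertible \cite[Chapter 9]{Si}.

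\begin{lem}\label{det3}
We have $\OS_\varepsilon\in\mathfrak{S}_3$ and $C^{-1}\le\det_3(\I-\OS_\varepsilon)\le C$, uniformly in $\varepsilon$ and $z_0$.
\end{lem}

\begin{proof}
As $\nu\in L^4$ and $|\xi|^{-1/2}\in L^{4,\infty}$, Cwikel's theorem \cite[Chapter 4]{Si} gives $\nu(-\Delta)^{-1/4}\in\mathfrak{S}_{4,\infty}\subset\mathfrak{S}_6$. Hence $\nu\dz^{-1}\nu\in\mathfrak{S}_3$. The rest of $\nu G\nu$ is a Hilbert--Schmidt operator that depends continuously on $z_0$. Factorise $\nu G\nu=X_1X_2$ with $X_1,X_2\in\mathfrak{S}_6$. Then $\OS_\varepsilon$ has the same nonzero eigenvalues as $g\mapsto X_2[\varepsilon\overline{X_1g}]$. Approximating $X_1$ and $X_2$ by operators of finite rank, we see that this operator depends continuously, in $\mathfrak{S}_3$, on $\varepsilon$ in the weak-$*$ topology. Thus $\det_3(\I-\OS_\varepsilon)$ is a continuous real function of $(\varepsilon,z_0)$ on a compact connected set, and it equals one when $\varepsilon=0$. It suffices to show that it has no zeros.

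If $\OS_\varepsilon g=g$, then $g=\nu F$, where $F=G[\nu\varepsilon\overline{g}]$ solves $\dz F=|q|\varepsilon\overline{F}$. Set $\phi=iG[-i|q|\varepsilon\overline{F}/F]$, interpreting the quotient as zero where $F=0$. Then $\phi\in H^1(\D)$ is real on $\T$. Both $F$ and $e^{-\phi}$ belong to $W^{1,4/3}(\D)\subset L^4(\D)$, so the product rule applies and $e^{-\phi}F$ is holomorphic. It is imaginary on $\T$ and vanishes at $z_0$, so $F=0$.
\end{proof}

Let $\OS$ denote $\OS_\varepsilon$ with $\varepsilon=q/|q|$, and $\varepsilon=0$ where $q=0$. By the lemma, for each holomorphic $p$ on $\D$ the equation $F=p+G[q\overline{F}]$ has a unique solution in $L^4_{\mathrm{loc}}(\D)$, namely
\begin{equation}\label{Fp}
F_p=p+G\big[\nu\varepsilon\,\overline{(\I-\OS)^{-1}[\nu p]}\big].
\end{equation}
Every solution $F\in L^4(\D)$ of \eqref{vekua} that is smooth up to $\T$ is of this form, with $\Re p=\Re F$ on $\T$ and $p(z_0)=F(z_0)$. It is therefore determined by these data, and so it comes from a pair $u,v$ as above. In particular,
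\begin{equation}\label{cauchy}
(\Im F)'=\Lambda_\sigma[\Re F]\quad\text{on }\T.
\end{equation}
This also shows that weak solutions of finite energy are unique, so our $\Lambda_\sigma$ agrees with that of \cite{NRT}.

Consider now the Schwarz kernel
$$
p_y(z)=\frac{1}{2\pi}\frac{e^{iy}+z}{e^{iy}-z},\qquad p_y(e^{ix})=\frac{i}{2\pi}\cot\frac{x-y}{2}.
$$
Applying \eqref{cauchy} to $F_p$ with $p=\int p_y\,\varphi(y)\,dy$, we see that $\Lambda_\sigma-\Lambda_1$ has kernel $\partial_x\Im(F_{p_y}-p_y)(e^{ix})$. This is real analytic, because the Fourier series of $p_y$ in $y$ converges geometrically on $\D_r$, and $Gg$ is holomorphic across $\T$. Hence $\Lambda_\sigma$ is admissible and
\begin{equation}\label{kernel}
K(x,y)=\partial_x\Im F_{p_y}(e^{ix}).
\end{equation}

\begin{lem}\label{necessary}
There is a $c>0$ such that $\delta_n(\Lambda_\sigma)\ge c\,n^{-E(\sigma)}$ for all $n\ge1$.
\end{lem}

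\begin{proof}
Fix $x_0,\ldots,x_n,y_1,\ldots,y_n$ and write $\Gamma F=(\Im F(e^{ix_i}))_{i=1}^n$. Let $\Gamma_0$ be the restriction of $\Gamma$ to the real span of the functions $p_j=p_{y_j}-p_{y_j}(z_0)$. Its matrix has determinant $M_{\Lambda_1}\neq0$. For the constant function $p=i$ we have $F_p=ie^{-\ell}$, which is constant on $\T$. So by \eqref{kernel}, the matrix with columns $\Gamma F_{p_j}$ has determinant $M_{\Lambda_\sigma}$. Using \eqref{Fp} and the identity $\det(\I+XY)=\det(\I+YX)$, we obtain
$$
\frac{M_{\Lambda_\sigma}}{M_{\Lambda_1}}=\det\big((\I-\OS')(\I-\OS)^{-1}\big),
$$
where $\OS'$ is defined like $\OS$, with $G$ replaced by $G'=G-\Gamma_0^{-1}\Gamma G$. As $\OS'-\OS$ has finite rank, it follows that
\begin{equation}\label{ratio}
\frac{M_{\Lambda_\sigma}}{M_{\Lambda_1}}=\frac{\det_3(\I-\OS')}{\det_3(\I-\OS)}\exp\Big(-\tr(\OS'-\OS)-\tfrac12\tr\big((\OS')^2-\OS^2\big)\Big).
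\end{equation}
Indeed, this expression for the determinant is immediate when $\OS$ has finite rank, and it extends by continuity with $\OS'-\OS$ held fixed.

The rational function
$$
Q(z)=\prod_{j=1}^ne^{i(y_j-x_j)/2}\,\frac{z-e^{ix_j}}{z-e^{iy_j}}
$$
is real on $\T$. The function $G'g$ solves $\dz F=g$ and is imaginary on $\T$. It vanishes at every $e^{ix_i}$ and has at most simple poles at the $e^{iy_j}$. Dividing by $Q$, we deduce that $G'g=Q\,G[g/Q]$. Hence $Q^{-1}\OS'Q=\OS_{\varepsilon\overline{\omega}}$, where $\omega=Q/\overline{Q}$ is unimodular. By Lemma~\ref{det3}, the first factor in \eqref{ratio} is bounded below by a positive constant that does not depend on the points or their number.

The kernels of $G'$ are $\alpha\,Q(z)/Q(w)$ and $\beta\,Q(z)/\overline{Q(w)}$. Since $\OS'-\OS$ has finite rank and $(\OS')^2-\OS^2=(\OS'-\OS)\OS'+\OS(\OS'-\OS)$, both traces can be computed by integrating kernels. The map $c\mapsto\lambda_1c+\lambda_2\overline{c}$ has trace $2\Re\lambda_1$, so
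$$
\tr(\OS'-\OS)=2\Re\int(\omega(z)-1)\,\beta(z,z)\,\overline{q(z)}\,dz=O(1)
$$
and
\begin{align*}
\tfrac12\tr\big((\OS')^2-\OS^2\big)={}&\Re\iint\big(\omega(z)\overline{\omega(w)}-1\big)\,\alpha(z,w)\overline{\alpha(w,z)}\;\overline{q(z)}q(w)\,dzdw\\
&+\Re\iint\big(\omega(z)\omega(w)-1\big)\,\beta(z,w)\beta(w,z)\,\overline{q(z)q(w)}\,dzdw.
\end{align*}
The last integral is $O(1)$. In the first, we have
$$
\alpha(z,w)\overline{\alpha(w,z)}=-\frac{1}{\pi^2|z-w|^2}+O\Big(\frac{1}{|z-w|}\Big),
$$
and the error term contributes $O(1)$ by Young's inequality.

On $\D_r$ we have $|\nabla\omega|\le C|Q'/Q|\le Cn$. Set $\kappa_n(z)=(|z|^2+n^{-2})^{-1}$. By scaling, the function $\min\{1,n|z|\}\,(|z|^{-2}-\kappa_n(z))$ has a finite $L^1$-norm that is independent of $n$. Another application of Young's inequality therefore gives
\begin{multline*}
-\tfrac12\tr\big((\OS')^2-\OS^2\big)\\
=\frac{1}{\pi^2}\iint\kappa_n(z-w)\big(\omega(z)\overline{\omega(w)}-1\big)\,\overline{q(z)}q(w)\,dzdw+O(1).
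\end{multline*}
As $\kappa_n$ is a positive superposition of Gaussians, it is positive definite, and the term containing $\omega$ is nonnegative. The other term is at least
$$
-\frac{1}{\pi^2}\|q\|_2^2\int_{|z|<2}\kappa_n(z)\,dz=-\frac2\pi\|q\|_2^2\log n+O(1).
$$
We insert this into \eqref{ratio} and recall \eqref{energy}.
\end{proof}

\section{The scattering transform of a boundary operator}

From now on $\Lambda$ is an admissible operator satisfying \eqref{cond}, and constants may depend on it. We fix $0<\rho<1$ such that the Fourier coefficients of $B$ satisfy
\begin{equation}\label{rho}
\sum_{j,l}|\widehat{B}(j,l)|\,\rho^{-|j|-|l|}<\infty.
\end{equation}
Let $\WA$ be the Banach algebra of functions on $\T$ with norm $\|f\|_\WA=\sum|\widehat{f}(j)|\rho^{-|j|}$. Let $P_+$ and $P_-$ be the projections of $L^2(\T)$ onto the spaces $H_+$ and $H_-$ of functions with nonnegative and with negative frequencies, respectively. We use normalised measure in $L^2(\T)$, and $\e$ will run through the real orthonormal basis $\{z^j,iz^j\}_{j\ge0}$ of $H_+$.

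As $B$ has mean zero in each variable, we can write $B=\partial_xh$, where $h$ also has mean zero in each variable. We define
$$
Tp(x)=i\int_0^{2\pi}h(x,y)\,\Re p(y)\,dy,\qquad p\in H_+.
$$
Then $\|T\e\|_\WA\le C\rho^j$ when $\e$ has degree $j$, and $T$ annihilates constants. Moreover, $\I+T$ is an isomorphism from $H_+$ onto the closed real subspace of Cauchy data
$$
W=\{u+iv\in L^2(\T)\,:\,v'=\Lambda u\},
$$
where $u$ and $v$ are real. For $\Phi\in\WA\cap H_+$ we set
$$
\Pi_\Phi=e^\Phi P_+e^{-\Phi},\qquad D(\Phi)=\det\nolimits_{H_+}(\I+\Pi_\Phi T).
$$
This is a real version of the tau function of Segal and Wilson \cite{SW}. The next lemma shows that it is very nearly an average of the ratios $M_\Lambda/M_{\Lambda_1}$.

\begin{lem}\label{average}
Let $\lambda=1+\|\Phi\|_\WA$. For each integer $L\ge1$, there is an operator $Y$ of finite rank on $H_+$ such that
\begin{equation}\label{Y}
\det(\I+Y)\ge\delta_{2L}(\Lambda),\qquad\sum_\e\|(Y-\Pi_\Phi T)\e\|_2\le CLe^{6\lambda}\rho^L.
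\end{equation}
Consequently $D(\Phi)\ge c\lambda^{-2A}$, with $c>0$ independent of $\Phi$.
\end{lem}

\begin{proof}
Let $N=2L+1$, $y_l=2\pi l/N$ and $x_l=y_l+\pi/N$, and consider the sampling map
$$
Vf=\big((\Re f(y_l))_{l=1}^N,(\Im f(x_l))_{l=1}^N\big)\in\R^{2N}.
$$
If each coordinate is given mass $1/N$, then $V$ is an isometry on the trigonometric polynomials of degree at most $L$. Let $\mathcal{P}\subset H_+$ consist of the polynomials of degree at most $L$, and let $T_N$ be defined like $T$, with the integral replaced by its Riemann sum over the points $y_l$. We write $J_1$ and $J$ for the restrictions to $\mathcal{P}$ of $V$ and $V(\I+T_N)$.

As coordinates of $p\in\mathcal{P}$ we take $u_l=\Re p(y_l)$ and the mean $v_0$ of $\Im p$. Then
\begin{equation}\label{J}
Jp=\Big((u_l)_l,\ \Big(v_0+\frac{2\pi}{N}\sum_lH(x_i,y_l)u_l\Big)_i\Big),
\end{equation}
where $H(x,y)=\frac{1}{2\pi}\cot\frac{x-y}{2}+h(x,y)$, and $J_1$ is given by the same formula with $h=0$. To check this, note that $\frac{2\pi}{N}\sum_lp_{y_l}(z)e^{ijy_l}$ equals $2z^j/(1-z^N)$ for $0<j<N$, and $(1+z^N)/(1-z^N)$ for $j=0$. As $z^N=-1$ at the points $x_i$, the Riemann sum there reproduces the conjugate function of $\Re p$ exactly.

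Since $\partial_xH=K$, every maximal minor of the matrix \eqref{J} has the form $\pm(2\pi/N)^nM_\Lambda(x;y)$, with $n+1$ of the points $x_i$ and $n\le2L$ of the points $y_l$. The sign does not depend on $\Lambda$. Let $w=|e^{-\Phi}|^2$, which acts on $\R^{2N}$ as the diagonal matrix of its values at the sample points. By the Cauchy--Binet formula, the quotient
\begin{equation}\label{cb}
\frac{\det(J_1^*wJ)}{\det(J_1^*wJ_1)}
\end{equation}
is a convex combination of ratios $M_\Lambda/M_{\Lambda_1}$, so it is at least $\delta_{2L}(\Lambda)$. Let $\Pi^N=(J_1^*wJ_1)^{-1}J_1^*wV$ be the weighted least squares projection onto $\mathcal{P}$. We take $Y=\Pi^NT_N$ on $\mathcal{P}$, and $Y=0$ on its orthogonal complement. Then \eqref{cb} equals $\det(\I+Y)$.

As $e^{-2\lambda}\le w\le e^{2\lambda}$, we have $\|\Pi^Nf\|_2\le Ce^{2\lambda}\|f\|_\infty$. Any $f\in\WA$ can be decomposed as
$$
f=\Pi_\Phi f+w^{-1}t,\qquad t=\overline{e^{-\Phi}}\,P_-[e^{-\Phi}f]\in H_-,
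$$
where $\Pi_\Phi f$ and $t$ have norm at most $e^{2\lambda}\|f\|_\WA$ in $\WA$. Truncating their Fourier series at degree $L$ changes them by at most $\rho^Le^{2\lambda}\|f\|_\WA$ in $L^\infty$. After the truncation, $\Pi^N$ fixes the first term. It annihilates the second, because $V$ is an isometry and $H_-$ is orthogonal to $\mathcal{P}$. Hence
$$
\|\Pi^Nf-\Pi_\Phi f\|_2\le Ce^{6\lambda}\rho^L\|f\|_\WA.
$$
If $\e\in\mathcal{P}$, then $(T_N-T)\e$ involves only the coefficients $\widehat{h}(j,l)$ with $|l|>L$, so $\|(T_N-T)\e\|_\WA\le C\rho^L$. If $\e$ has degree $j>L$, we use that $\|\Pi_\Phi T\e\|_2\le Ce^{2\lambda}\rho^j$. Summing over $\e$ completes the proof of \eqref{Y}.

Finally, let $\eta$ denote the sum in \eqref{Y}. By multilinearity in the columns and Hadamard's inequality,
$$
|\det(\I+Y)-D(\Phi)|\le(e^\eta-1)\prod_\e\big(1+\|\Pi_\Phi T\e\|_2\big)\le(e^\eta-1)\,e^{C\lambda^2}.
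$$
We take $L=\lceil C_1\lambda^2\rceil$ with $C_1$ large. Then the right-hand side is at most $\rho^{L/2}$, which is less than half of the lower bound for $\delta_{2L}(\Lambda)$ in \eqref{cond}.
\end{proof}

We write $\Pi_k$ and $D(k)$ when $\Phi=kz$. Since $\Pi_k(\I+T)=\I+\Pi_kT$ and $D(k)>0$, the map $\Pi_k:W\to H_+$ is invertible. For each $p\in H_+$ there is therefore a unique $\Psi_kp\in W$ such that
$$
P_+[e^{-kz}\Psi_kp]=p,
$$
and it depends smoothly on $k$. For constants $c\in\C$ we write
$$
\Psi_kc=c\,\psi_1+\overline{c}\,\psi_2,\qquad\psi=e^{kz}m.
$$
With $f_c=(\I+\Pi_kT)^{-1}[ce^{kz}]$, we have
\begin{equation}\label{mform}
c\,m_1+\overline{c}\,m_2=c+P_-[e^{-kz}Tf_c].
\end{equation}
Thus $m_1$ and $m_2$ extend holomorphically to $|z|>\rho$, smoothly in $k$, and
$$
m_1=1+a(k)z^{-1}+O(z^{-2}),\qquad m_2=b(k)z^{-1}+O(z^{-2}).
$$
We call $b$ the scattering transform of $\Lambda$. As $W$ contains the constants, $m(z,0)=(1,0)$.

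We now argue as in \cite[Section 2]{AFR}. Let a dot denote the derivative with respect to $k$ in the direction $\kappa\in\C$, and let $\res$ denote the coefficient of $z^{-1}$. Differentiating the definition of $\Psi_kp$ and using uniqueness, we obtain
\begin{equation}\label{dot}
\dot\Psi_kp=\Psi_k\big[\kappa zp+\kappa\res(e^{-kz}\Psi_kp)\big].
\end{equation}
When $p=c$, the residue is $ac+b\overline{c}$, and $\Psi_k[\kappa cz]$ involves only $\kappa c$ and $\overline{\kappa c}$. Comparing the coefficients of $\overline{\kappa}c$ and of $\kappa\overline{c}$, we find that $\psi$ solves \eqref{ksys} on $\T$, and hence for all $|z|>\rho$. The coefficient of $z^{-1}$ in the equation $\dk m_1=\overline{b}m_2$ gives $\dk a=|b|^2$.

The function $b$ can be recovered from the determinant. For related equations satisfied by Fredholm determinants, see \cite{GN}.

\begin{lem}\label{bL2}
We have $\Delta\log D(k)=-4|b(k)|^2$. Moreover, $b$ belongs to $L^2$ and satisfies \eqref{sym}.
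\end{lem}

\begin{proof}
Since $\dot\Pi_kf=-\kappa e^{kz}\res(e^{-kz}f)$, we have
\begin{equation}\label{ranktwo}
(\Pi_k|_W)^{-1}\dot\Pi_kf=-\Psi_k\big[\kappa\res(e^{-kz}f)\big].
\end{equation}
The derivative of $\log D$ is the trace of this operator on $W$. This equals the trace of $c\mapsto-\kappa(ac+b\overline{c})$, which is $-2\Re(\kappa a)$. Hence $\partial_k\log D=-a$, and the first assertion follows. By Jensen's formula,
\begin{equation}\label{jensen}
\frac{1}{2\pi}\int_0^{2\pi}\log D(Re^{i\theta})\,d\theta=\log D(0)-\frac2\pi\int_{|k|<R}|b(k)|^2\log\frac{R}{|k|}\,dk.
\end{equation}
By Lemma~\ref{average}, the left-hand side is at least $-2A\log R-C$ for $R\ge1$. Dividing by $\log R$ and letting $R\to\infty$, we see that $b\in L^2$.

If $f=u+iv$ and $\tilde f=\tilde u+i\tilde v$ are smooth elements of $W$, then by the symmetry of $\Lambda$,
$$
\Im\int_\T f\,d\tilde f=\int_0^{2\pi}(u\,\Lambda\tilde u-\tilde u\,\Lambda u)\,dx=0.
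$$
We take $f=\Psi_{-k}c$ and $\tilde f=\Psi_k\tilde c$. The exponentials cancel, and evaluating the integral by residues gives
$$
\Re\Big(kc\big(a(k)\tilde c+b(k)\overline{\tilde c}\big)+k\tilde c\big(a(-k)c+b(-k)\overline{c}\big)\Big)=0.
$$
The vanishing of the coefficient of $c\overline{\tilde c}$ is \eqref{sym}.
\end{proof}

For genuine conductivities, the first inequality of the next lemma goes back to \cite{AP}. We will deduce it from a version of Sato's formula; see \cite{SW}.

\begin{lem}\label{contract}
If $|\zeta|>\rho$, then $|m_2(\zeta,k)|\le|m_1(\zeta,k)|$. If $|\zeta|\ge2/\rho$, then also
$$
|m_1(\zeta,k)|^2\ge c(1+|k|)^{-2A}D(k)^{-1}.
$$
\end{lem}

\begin{proof}
Choose $r$ with $\rho<r<\min\{1,|\zeta|\}$. By the bound for $\|T\e\|_\WA$, the operator $T$ is of trace class from the Hardy space of $\D_r$ to $L^2(\partial\D_r)$. Working on this smaller circle, we can define $D(\Phi)$ for every $\Phi$ that is holomorphic near $\overline{\D_r}$, and it is continuous under uniform convergence on $\overline{\D_r}$. The two definitions agree when $\Phi\in\WA\cap H_+$. Indeed, the matrix of $\I+\Pi_\Phi T$ in the basis $\{z^j,iz^j\}$ does not depend on the circle, and the determinant is the limit of its leading principal minors. Approximating $\Phi$ by polynomials and using Lemma~\ref{average}, we see that $D(\Phi)\ge0$ always.

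We take $\Phi=kz+\log(1-z/\zeta)$. Since
$$
(1-z/\zeta)\,P_+\big[(1-z/\zeta)^{-1}F\big]=P_+F+(P_-F)(\zeta),
$$
we have $\Pi_\Phi f=\Pi_kf+e^{kz}\,P_-[e^{-kz}f](\zeta)$. This is a perturbation of real rank at most two. By \eqref{mform}, the quotient $D(\Phi)/D(k)$ is the determinant of $c\mapsto c\,m_1(\zeta,k)+\overline{c}\,m_2(\zeta,k)$. That is,
$$
|m_1(\zeta,k)|^2-|m_2(\zeta,k)|^2=\frac{D(\Phi)}{D(k)}\ge0.
$$
If $|\zeta|\ge2/\rho$, then $\|\Phi\|_\WA\le|k|/\rho+1$, and Lemma~\ref{average} gives the second inequality.
\end{proof}

\section{The characterisation}

To identify $m$ with the solutions of Lemma~\ref{inverse}, we must understand its behaviour for large $k$. There is no potential yet to which \eqref{nrt2} could be applied. Instead we will combine the Fourier multiplier of the modulated Cauchy transform with the holomorphic dependence on $z$.

\begin{lem}\label{asym}
There is a holomorphic function $\gamma$ on $\{|z|>\rho\}$, bounded on $\{|z|\ge1\}$, such that
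$$
e^{-\gamma(z)}m(z,\cdot)\in(1,0)+L^4(\C),\qquad|z|>\rho.
$$
Moreover, $m$ is bounded on $\T\times\C$.
\end{lem}

\begin{proof}
By Lemma~\ref{contract}, the singularities of $\mu=m_2/m_1$ in the variable $z$ are removable and $|\mu|\le1$. As $\mu=bz^{-1}+O(z^{-2})$, it follows that $|b|\le1$, and so $b\in L^3$. We define
$$
\phi(z,k)=\frac1\pi\int_{\R^2}\Big(\frac{1}{k-\kappa}+\frac1\kappa\Big)\overline{b(\kappa)}\,\mu(z,\kappa)\,d\kappa.
$$
This is holomorphic in $z$, and $|\phi(z,k)|\le C|k|^{1/3}$ by H\"older's inequality. We have $\dk\phi=\overline{b}\mu$ and $\partial_k\phi=\mathcal{B}[\overline{b}\mu]$, where the Beurling transform $\mathcal{B}$ is an isometry of $L^2$ \cite[Chapter 4]{AIM}. Since $\dk m_1=\overline{b}\mu m_1$, the function $m_1e^{-\phi}$ is entire in $k$, and it equals one at $k=0$.

Suppose first that $|z|\ge2/\rho$. By Lemma~\ref{contract}, the function $U=\log|m_1e^{-\phi}|$ is harmonic in $k$, and its negative part is at most $C(1+|k|)^{1/3}+\frac12\log^+D(k)$. By \eqref{jensen} and the lower bound for $D$, the mean of $\log^+D$ over $|k|=R$ is $O(\log R)$ as $R\to\infty$. As $U$ has mean zero, the mean of $|U|$ is $O(R^{1/3})$, so $U$ is constant. Thus $m_1=e^\phi$ for $|z|\ge2/\rho$, and then for all $|z|>\rho$ by analytic continuation.

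The second equation in \eqref{ksys} now becomes
\begin{equation}\label{riccati}
(\partial_k+z)\mu=b-\mu\,\mathcal{B}[\overline{b}\mu],
\end{equation}
and for each $z$ the right-hand side has $L^2$-norm at most $2\|b\|_2$. The operator $\partial_k+z$ has Fourier multiplier $z-\zeta$, where $\zeta=-i\overline{\xi}/2$ and $\xi$ is dual to $k$. Fix $z_1$ and $\eta>0$ with $|z_1|>\rho+3\eta$. Let $P$ be a Fourier multiplier with smooth symbol taking values in $[0,1]$, equal to one where $|\zeta-z_1|\le\eta$ and to zero where $|\zeta-z_1|\ge2\eta$. Then \eqref{riccati} gives
$$
\|(\I-P)\mu(z_1,\cdot)\|_2\le\frac{2\|b\|_2}{\eta},\qquad\sup_{|z-z_1|=3\eta}\|P\mu(z,\cdot)\|_2\le\frac{2\|b\|_2}{\eta}.
$$
By the mean value property in $z$, the second bound also holds at $z=z_1$. Hence $\|\mu(z_1,\cdot)\|_2\le4\|b\|_2/\eta$.

It follows that $\overline{b}\mu(z,\cdot)$ is bounded in $L^1\cap L^\infty$, uniformly for $|z|\ge r$, whenever $r>\rho$. We can therefore split $\phi$ as
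$$
\phi=\gamma(z)+\dk^{-1}[\overline{b}\mu],\qquad\gamma(z)=\frac1\pi\int_{\R^2}\overline{b(\kappa)}\,\mu(z,\kappa)\,\frac{d\kappa}{\kappa}.
$$
Both terms are bounded for $|z|\ge r$. The first is holomorphic, and the second belongs to $L^4$ as a function of $k$, by the Hardy--Littlewood--Sobolev inequality. As $m=e^\phi(1,\mu)$ and $\mu(z,\cdot)\in L^2\cap L^\infty$, the lemma follows.
\end{proof}

\begin{thm}\label{main}
An operator $\Lambda$ is the Dirichlet-to-Neumann map of a conductivity $\sigma\in\CC$ if and only if it is admissible and there are $c,A>0$ such that
$$
\delta_n(\Lambda)\ge c\,n^{-A},\qquad n\ge1.
$$
In that case $\sigma$ is unique, and it equals one on $\{|z|>\rho\}$ whenever \eqref{rho} holds. Moreover, for some $c'>0$,
$$
c'n^{-E(\sigma)}\le\delta_n(\Lambda)\le n^{-E(\sigma)+o(1)}\qquad\text{as }n\to\infty.
$$
\end{thm}

\begin{proof}
Necessity and the lower bound for $\delta_n(\Lambda)$ were proved in the third section, and uniqueness is part of \cite{NRT}. So let $\Lambda$ be admissible and satisfy \eqref{cond}, and let $b$ be its scattering transform. By Lemma~\ref{bL2} we can apply Lemma~\ref{inverse}, which provides $q=\dz\ell$ and $\widetilde m$. By Lemma~\ref{asym} and the uniqueness statement of Lemma~\ref{inverse},
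$$
\widetilde m=e^{-\gamma}m\quad\text{almost everywhere on }\{|z|>\rho\}\times\C.
$$
Thus, for almost every $k$, the function $\widetilde m_2$ is holomorphic on $\{|z|>\rho\}$ and $\widetilde m_1$ has no zeros there. The second equation in \eqref{zsys} then forces $q$ to vanish on this set. After subtracting a constant from $\ell$, we obtain $\sigma=e^{2\ell}\in\CC$ with $\sigma=1$ on $\{|z|>\rho\}$.

Let $W_\sigma$ be the space of Cauchy data of $\Lambda_\sigma$. For almost every $k$, the function $e^{kz}(c\,\widetilde m_1+\overline{c}\,\widetilde m_2)$ belongs to $L^4(\D)$ and solves \eqref{vekua}, and it is holomorphic near $\T$. By \eqref{cauchy},
$$
e^{-\gamma}\Psi_kc\in W_\sigma.
$$
As $W_\sigma$ is closed, this holds for every $k$. Taking $k=0$ and $c=1$, we see that $e^{-\gamma}=u+iv$ belongs to $W_\sigma$. This function has no positive frequencies, so $\Lambda_\sigma u=v'=-\Lambda_1u$. Since $\Lambda_\sigma$ is nonnegative, $u$ and $v$ are constant. Now $m_1\to1$ as $|z|\to\infty$, while $\widetilde m_1(\cdot,k)-1\in L^4$ for almost every $k$, and so $e^{-\gamma}=1$.

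We have shown that $\Psi_kc\in W_\sigma$ for all $k$ and $c$. Differentiating in $k$ and using \eqref{dot}, we find by induction that $\Psi_k[cz^j]\in W_\sigma$ for all $j\ge0$. As $\Psi_0$ is an isomorphism from $H_+$ onto $W$, it follows that $W\subset W_\sigma$. Every smooth real function is the real part of an element of $W$, so $\Lambda=\Lambda_\sigma$.

For the upper bound on $\delta_n(\Lambda)$, we return to \eqref{Y} with a better choice of $L$. Fix $p\in H_+$ and let $F=e^{-kz}(\Pi_k|_W)^{-1}p$. By \eqref{ranktwo},
$$
\dot F=-\kappa zF+e^{-kz}\Psi_k[\kappa\res F].
$$
As $m$ is bounded on $\T\times\C$, we have $\|\dot F\|_2\le C|\kappa|\|F\|_2$, and Gr\"onwall's inequality gives $\|(\I+\Pi_kT)^{-1}\|\le Ce^{C|k|}$. The sum in \eqref{Y} dominates the trace norm of $Y-\Pi_kT$. Hence
$$
\delta_{2L}(\Lambda)\le D(k)\det\big(\I+(\I+\Pi_kT)^{-1}(Y-\Pi_kT)\big)\le D(k)\exp\big(CLe^{C|k|}\rho^L\big).
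$$
We take $L=\lfloor n/2\rfloor$ and $|k|=c_1n$, with $c_1>0$ small. Then $\delta_n(\Lambda)\le2D(k)$ for all large $n$. Averaging the logarithm over this circle and using \eqref{jensen}, we obtain
$$
\log\delta_n(\Lambda)\le-\Big(\frac2\pi\|b\|_2^2+o(1)\Big)\log n.
$$
By Plancherel's identity and \eqref{energy}, we have $\frac2\pi\|b\|_2^2=\frac2\pi\|q\|_2^2=E(\sigma)$, which completes the proof.
\end{proof}

\begin{rem}\label{smooth}
Higher regularity can be read from $|b|^2=-\frac14\Delta\log D$. For $z\in\T$, equation \eqref{riccati} shows that $\mu(z,\cdot)$ is bounded in $W^{1,2}\cap W^{1,4}$, and so $b=\frac{1}{2\pi i}\int_\T\mu\,dz$ belongs to this space. For $j\ge1$, the spaces $W^{j,2}\cap W^{j,4}$ are algebras preserved by $\mathcal{B}$, so by induction $b$ belongs to all of them. Thus $b$ is a Schwartz function as soon as it decays faster than every power. It follows that $\sigma$ is smooth if and only if $\Delta\log D$ decays faster than every power.

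Similarly, for $0<s<1$, the transform $\FF$ preserves the space $H^{s,s}=\{q\in H^s:|z|^sq\in L^2\}$ considered in \cite{AFR}; see \cite{BOP}. Hence $\log\sigma\in H^{1+s}$ if and only if $|k|^{2s}\Delta\log D$ is integrable.
\end{rem}

\begin{rem}\label{hole}
Condition \eqref{cond} cannot be weakened to $\delta_n(\Lambda)\ge0$. The disc with an insulating hole $\D_r$ has the admissible Dirichlet-to-Neumann map
$$
\Lambda e^{ijx}=|j|\,\frac{1-r^{2|j|}}{1+r^{2|j|}}\,e^{ijx}.
$$
Take smooth radial conductivities $\sigma_l\le1$ that equal one outside $\D_r$ and decrease to zero inside. The eigenvalues of $\Lambda_{\sigma_l}$ lie between those of $\Lambda$ and $\Lambda_1$, and they converge to the former. The kernels of $\Lambda_{\sigma_l}-\Lambda$ therefore tend to zero uniformly, and $\delta_n(\Lambda)\ge0$ for all $n$. If we had $\Lambda=\Lambda_\sigma$ with $\sigma\in\CC$, then $\sigma$ would equal one outside $\D_r$ by Theorem~\ref{main}. Comparing energies, the solution with boundary values $\cos x$ would be constant in $\D_r$ and equal to $(|z|+r^2|z|^{-1})\cos x/(1+r^2)$ outside. These functions have different traces on $\partial\D_r$, which is impossible.
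\end{rem}

\end{document}
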